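# Counting and uniform sampling in polynomial time on all fibers of the complete independence model for multiway contingency tables

Claude

*Autonomous unpublished manuscript*

We study the fibers of the complete independence model, that is, the sets of $m$-way contingency tables with given one-way marginals. We show that, for every fixed $m$, the number of tables in a fiber can be approximated to any relative accuracy, and a table can be sampled almost uniformly, in randomized polynomial time. The numbers of levels are unrestricted, the marginals are arbitrary, and they may be given in binary. The same conclusion follows for decomposable models with a single minimal vertex separator.

## 1. Introduction

Diaconis and Sturmfels (1998) introduced Markov bases in order to sample from the fibers of a log-linear model. For decomposable models the algebraic side of this programme is well understood. Dobra (2003) constructed Markov bases of primitive moves, and Hara, Aoki and Takemura (2010) determined all minimal and minimal invariant Markov bases, with the complete independence model as their running example. A Markov basis connects every fiber, but it does not tell us whether a fiber can be sampled in reasonable time. For the complete independence model the hypergeometric distribution is sampled by permuting the observations of each variable. The difficult problems are to sample the uniform distribution, which underlies the volume test of Diaconis and Efron (1985), and to count the tables.

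For two-way tables exact counting is #P-hard (Dyer, Kannan and Mount (1997)). Approximation and sampling algorithms were found for large marginals in the same paper, for a bounded number of rows (Cryan and Dyer (2003)), for smooth marginals in quasi-polynomial time (Barvinok *et al.* (2010)) and for sparse marginals (Arman, Gao and Wormald (2021)). Arbitrary two-way marginals were treated only recently (OpenAI (2026a, 2026b); Chen and Liu (2026)). A two-way fiber is the intersection of two polymatroid base sets, whereas an $m$-way fiber is the intersection of $m$ of them, so these theorems do not cover $m\ge3$. For $m\geq3$ there are asymptotic formulas for sufficiently regular marginals (Barvinok and Hartigan (2010); Benson-Putnins (2014)) and importance sampling methods without a general performance guarantee (Chen, Dinwoodie and Sullivant (2006)). To our knowledge no polynomial-time algorithm for arbitrary marginals was known even for $m=3$.

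The purpose of this paper is to give such an algorithm for every fixed $m$ (Theorem 5). For $m=3$ it approximates the numbers by which Pak and Panova (2020) bound Kronecker coefficients. The proof does not use the two-way results.

We attach a random permutation to each cell and sum out its fixed points. This replaces the marginal constraints by convex potentials. After the slopes of these potentials are restricted to suitable windows, the cells that can be large are replaced by log-concave continuous variables, and the other cells are sampled by a Markov chain. Attaching permutations is the orbit-counting device of Jerrum (1993). The spectral gap is obtained by the Bochner method of Boudou *et al.* (2006), which Chen and Liu (2026) also apply to softened constraints. The passage from a crude approximation to an accurate one follows Sinclair and Jerrum (1989).

The paper is organized as follows. In Section 2 we fix notation and sum out the fixed points. In Section 3 we define the windows and construct the continuous approximation. In Section 4 we prove a Poincaré inequality for it. In Section 5 we show that suitable windows exist for all marginals. The algorithms are given in Section 6, and Section 7 contains some remarks.

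## 2. Preliminaries

Fix $m\ge2$, and let $\Delta=\{1,\dots,m\}$ be the set of variables. A *slice* $j$ of a variable $\delta$ is the set of cells $i$ having a given level of $\delta$. A table $\mathbf n=\{n(i)\}$ has marginals $\mathbf b=A\mathbf n=(b_j)$ and sample size $N$. We write $\mathcal F_{\mathbf b}$ for the fiber and $Z(\mathbf b)=|\mathcal F_{\mathbf b}|$. We delete levels with $b_j=0$ and let $I$ be the largest number of levels of a variable. "Polynomial" means polynomial in $I$ and $\log N$. Real numbers are computed to polynomially many bits.

We use the following known facts.

* **(F1)** For bounded $I$, $Z(\mathbf b)$ can be computed in polynomial time (Barvinok (1994)).
* **(F2)** Let $U$ be convex and $2^B$-Lipschitz on a ball of radius $2^B$ in $\mathbb R^p$, and given by an evaluation oracle. Then $e^{-U}$ can be sampled and integrated on the ball to accuracy $\varepsilon$ in time polynomial in $p$, $B$ and $1/\varepsilon$ (Lovász and Vempala (2006)).
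* **(F3)** For independent integer random variables with log-concave laws, the conditional expectation of a coordinatewise increasing function, given their sum, increases with the sum (Efron (1965)).
* **(F4)** A lazy reversible chain with conductance $\Phi$ has spectral gap at least $\Phi^2/2$ (Sinclair and Jerrum (1989)).

By (F1) we may assume that $I$ exceeds a constant depending on $m$. The letters $c,C$ denote positive constants depending only on $m$. A quantity is *negligible* if it is $O(e^{-I^c})$, and "w.h.p." means outside an event of negligible probability. All estimates are uniform in $\mathbf b$. We use the scales
$$\eta=I^{-\varepsilon_1},\qquad L=\lceil\eta^{-2}\rceil,\qquad Q=I^{\varepsilon_2},\qquad R=\lceil I^{\varepsilon_3}\rceil .$$
We choose first $\varepsilon_3$, then $\varepsilon_2$, then $\varepsilon_1$, so small that the finitely many inequalities of the forms $R^C\le I^c$, $Q^C\le R^c$ and $L^C\le Q^c$ used below hold.

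Let $D(u)=\sum_{k\le u}(-1)^k/k!$ be the probability that a permutation of $u$ objects has no fixed point. Thus $D(0)=1$, $D(1)=0$, and $1/3\le D(u)\le1/2$ for $u\ge2$.

Draw $\mathbf n$ uniformly from $\mathcal F_{\mathbf b}$, and in each cell draw a uniform permutation of $n(i)$ objects. Let $u(i)$ be the number of objects moved. Then $\mathbf s=\mathbf b-A\mathbf u$ is the vector of marginals of the fixed points, and we write $|\mathbf s|=N-\sum_i u(i)$ for their number. The probability of a value $u(i)$, given $\mathbf n$, is $D(u(i))/(n(i)-u(i))!$. Also $\sum_{A\mathbf f=\mathbf s}\prod_i f(i)!^{-1}=|\mathbf s|!^{m-1}/\prod_js_j!$. Hence
$$\Pr(\mathbf u)=\frac1{Z(\mathbf b)}\prod_iD(u(i))\,\frac{|\mathbf s|!^{\,m-1}}{\prod_js_j!}.\tag{2.1}$$
For $S>0$ define
$$F(S)=\sum_{\mathbf u:\ \mathbf s\ge0}\ \prod_iD(u(i))\,\frac{S^{(m-1)|\mathbf s|}}{\prod_js_j!},\tag{2.2}$$
and let $P_S$ be the law of $\mathbf u$ with these weights.

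**Lemma 1.** *For every $S$, $e^{-(m-1)S}F(S)\le Z(\mathbf b)$. There is an integer $S_0\in[I/2,2I^m]$ such that $e^{-(m-1)S_0}F(S_0)\ge cI^{-m^2}Z(\mathbf b)$.*

**Proof.** By (2.1),
$$e^{-(m-1)S}F(S)/Z(\mathbf b)=E\big[(e^{-S}S^{|\mathbf s|}/|\mathbf s|!)^{m-1}\big]\le1.\tag{2.3}$$
The number $k$ of positive cells of $\mathbf n$ lies in $[I,I^m]$. Given $\mathbf n$, the variable $|\mathbf s|$ has mean $k$ and variance at most $k$. So some $S_0\in[I/2,2I^m]$ has $\Pr(|\mathbf s|=S_0)\ge I^{-m}/4$. Stirling's formula completes the proof. □

**Lemma 2.** *Let $S\ge S_0$, and let $M_\delta$ be the largest $s_j$ over the slices of $\delta$. Under $P_S$ the following hold w.h.p.*

(a) *$|\mathbf s|\le10S$ and $|\operatorname{supp}\mathbf u|\le40mS$.*

(b) *$\prod_\delta(M_\delta-L)^+\le(1+\eta/200m)S^{m-1}$.*

(c) *If $u(i)\ge L+2$, then $\prod_{j\ni i}(s_j+L)\ge S^{m-1}/2$. Moreover $s_j+L\ge(M_\delta-L)/2$ for each $\delta$ and the slice $j\ni i$ of $\delta$.*

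(d) *If $S=S_0$ and $j,j'$ are slices of one variable with $b_j\ge b_{j'}$, then $s_j\ge s_{j'}-CL\big(L+\sqrt{s_j+s_{j'}}\big)$.*

**Proof.** (a) The density of $P_S$ with respect to (2.1) is the integrand of (2.3) divided by its mean. That mean is at least $I^{-m}e^{-(m-1)S}/4$. For $|\mathbf s|>10S$ the integrand is at most $e^{-14(m-1)S}$. Each positive cell has a fixed point with probability at least $1/2$. So if $\mathbf n$ has $k\ge40mS$ positive cells, then $|\mathbf s|\le10S$ has conditional probability at most $e^{-k/8}\le e^{-5mS}$.

(b), (c) If (b) fails, add $L$ to the cell in which the maximal slices meet. If the first part of (c) fails, subtract $L$ from $u(i)$. If the second part fails, move $L$ from $i$ to the cell obtained by changing its level of $\delta$ to the maximal one. For given cells each map is injective and multiplies the weight by at least $e^{c/\eta}$. A union bound over the cells finishes the proof.

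(d) The density of $P_{S_0}$ is at most $CI^{m^2}$, so we may work with (2.1). Let $k_j$ be the number of positive cells of $\mathbf n$ in $j$. By Bernstein's inequality $|s_j-k_j|\le L(1+\sqrt{k_j})$ w.h.p.

Condition on the other slices of the variable and on the sums $t_a$ of corresponding cells of $j$ and $j'$. The entries of $j$ are then independent uniform variables $X_a\in\{0,\dots,t_a\}$, conditioned on $\sum X_a=b_j\ge\frac12\sum t_a$. The quantity
$$k_j-k_{j'}=\sum_{t_a>0}\big(1_{X_a=t_a}-1_{X_a=0}\big)$$
is increasing in $X$. By (F3), its lower tail is bounded by its lower tail given $\sum X_a\le b_j$, which is at most twice the unconditional one. Hoeffding's inequality gives $k_j-k_{j'}\ge-L\sqrt{k_j+k_{j'}}$ w.h.p., and (d) follows. □

## 3. Clipped weights and their continuous approximation

### 3.1. Windows

Let $T_1,\dots,T_m>0$ satisfy $\prod_\delta T_\delta=S^{m-1}$, and write $T_j=T_\delta$ for a slice $j$ of $\delta$. The weight in (2.2) equals $\prod_iD(u(i))\prod_je^{-V_j^0(s_j)}$, where
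$$V^0_j(s)=\log\Gamma(s+1)-s\log T_j\quad(s>-1),\qquad V_j^0(s)=\infty\quad(s\le-1).$$

A *window* is a pair $-1\le l<h$. Its *core* is the set of $s\ge0$ with $l+h^{0.9}/10\le s\le h-h^{0.9}/10$, where the first inequality is omitted if $l=-1$. Put $\operatorname{sp}_r(x)=r\log(1+e^{x/r})$, $\operatorname{sp}_0(x)=x^+$, and
$$\xi(s)=1+l+\operatorname{sp}_r\big(h-l-\operatorname{sp}_{r'}(h-s)\big),\qquad r=(l+1)^{0.8},\quad r'=h^{0.8}.$$
Thus $\xi-1$ is a smooth truncation of $s$ to $[l,h]$. If the slice $j$ has a window, we define its potential by $V_j'=\psi(\xi_j)-\log T_j$, where $\psi$ is the digamma function. We normalize it by $V_j=V_j^0$ at the right end of the core, and put $V_j=\infty$ where $\xi_j=0$. A slice without a window has $V_j=V_j^0$.

An *admissible system* $\mathcal W$ consists of $S\ge I/2$, the numbers $T_\delta$, and windows $(l_j,h_j)$. For each variable having windows we require
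$$h_j\ge Q^{0.1},\quad h_j-l_j\ge h_j^{0.9}/2,\quad l_j\le b_j,\quad \sum_{j\text{ of }\delta}\min(b_j,T_\delta)\le3L^2S.\tag{3.1}$$
Each slice with a window is labelled *high*, in which case $l_j\ge(1-2\eta)T_j$, or *low*, in which case $h_j\le(1-\eta)T_j$. There are two types of system.

* *Balanced.* All variables have windows, $T_\delta\ge Q/3$, and $h_j\le(1+\eta/4m)T_j$.
* *Unbalanced.* One variable, which we number 1, has no windows, and $T_1\le3Q^2$. The other variables have windows with $h_j\le(1+R^{-4})T_j$. Each high slice is labelled *upper*, with $l_j\ge(1-2R^{-3})T_j$, or *middle*, with $h_j\le(1-R^{-3})T_j$. Each variable $\delta\ge2$ has a designated upper slice, its *top*, with $l_j\ge(1-R^{-4})T_j$.

Let $T_*$ be the smallest $T_\delta$ over the variables with windows. In the unbalanced type the top slices and (3.1) give $T_\delta\le CL^2S$ for $\delta\ge2$. Consequently
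$$T_*\ge S/Q^C,\qquad T_1\ge L^{-C},\qquad\sum_{j\text{ of }\delta}\min(b_j,T_\delta)/T_\delta\le Q^C\quad(\delta\ge2).\tag{3.2}$$

The derivative $\xi'$ is a product of two logistic factors. Differentiation shows that $0\le\xi'\le1$, that $V_j$ is convex with $V_j'\le\log(\xi_j/T_j)$, and that
$$V_j''\le C/\xi_j,\qquad|V_j'''|\le C\xi_j^{-1.8}\qquad\text{wherever }\xi_j\ge1.\tag{3.3}$$
For a high slice we have $V_j'=O(\eta)$, $V''_j\ge c/T_j$ on $[l_j,h_j]$, and
$$|V_j'''|\le CT_j^{-0.8}V_j'',\qquad|V_j^{(p)}|\le C_pT_j^{-p/2}\quad(p\ge2).\tag{3.4}$$
We always have $\xi_j\le h_j+2$. If $s\le b_j$ or $j$ is high, then also $\xi_j(s)\le C\min(b_j,T_j)$.

Let $\chi(x)=1/(1+e^{\eta x})$. The *clipped weight* of an array $\mathbf u$ of nonnegative integers is
$$w_{\mathcal W}(\mathbf u)=\prod_iD(u(i))\prod_je^{-V_j(s_j)}.$$
In the balanced type we multiply it by $\prod_i\chi(u(i)-N-I)$, which makes the sum finite. Let $F_{\mathcal W}$ be the total weight and $P_{\mathcal W}$ the corresponding law. Neither depends on how $S^{m-1}$ is split into the $T_\delta$.

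**Lemma 3.** *Up to a negligible relative error, $w_{\mathcal W}$ is at least the weight in (2.2), and it equals that weight when all $s_j$ lie in their cores. Up to the same error, the weight does not increase if windows are removed, or if a window $(l,h)$ is replaced by one whose core contains $[l^+,h]$ and whose lower edge is $-1$ in case $l<0$.*

**Proof.** On the core $|\xi(s)-1-s|\le Ch\,e^{-h^{0.1}/20}$, which remains negligible after integration over $[0,h]$. To the right of the core, $\xi$ is at most the corresponding function of the larger window, up to a negligible error that is needed only on $s\le h+1$. To the left the inequality is reversed. Integrating $\psi(\xi)$ outwards from the core compares the potentials. The factors $\chi$ are negligibly close to 1 when all $u(i)\le N$. □

We call $\mathcal W$ *tight* if under $P_{\mathcal W}$ all $s_j$ lie in their cores w.h.p. By Lemma 3, $P_{\mathcal W}$ is then at negligible total variation distance from $P_S$.

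### 3.2. Two continuous representations

Fix a constant $k$ with $I^{2m}\eta^k\to0$. Let $\mu_0=e\sum_uD(u)\delta_u$. For $B>0$ let $\mu_B$ be $B\delta_0$ plus Lebesgue measure on $(0,\infty)$. Let $\kappa(x)=(\pi R)^{-1}\operatorname{sech}(x/R)$, and let $\gamma$ be a standard normal variable.

**Lemma 4.** *There are a constant $A_0$ and computable smooth functions $\tau,\tau^\circ\colon\mathbb R\to[0,C]$, with second derivatives bounded by $C$, for which the measures*
$$\mu=\mu_{A_0}*\operatorname{law}(A_0\tau(\gamma)),\qquad\mu^\circ=\mu_{A_0R}*\operatorname{law}(A_0R\,\tau^\circ(\gamma))*\kappa$$
*have the following property. Let $g>0$ be integrable on $(0,\infty)$ with $|g^{(p)}|\le C\epsilon^pg$ for $1\le p\le k$. Then*
$$\int g\,d\mu=(1+O(\epsilon^k))\int g\,d\mu_0\quad(\epsilon=o(1)),\qquad\int g\,d\mu^\circ=(1+O((\epsilon R)^k))\int g\,d\mu_0\quad(\epsilon R=o(1)).$$
*Both $\mu$ and $\mu^\circ$ have bounded densities, equal to $1+O(e^{-x/R})$ for $x\ge0$.*

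**Proof.** The Laplace transform of $\mu_0$ is $G(w)/w$, where $G$ is analytic near 0 and $G(0)=1$. The transforms of $\mu_B$ and $\kappa$ are $(1+Bw)/w$ and $1/\cos(\pi Rw/2)$.

We want the transforms of $\mu$, $\mu^\circ$ and $\mu_0$ to agree up to $O(w^k)$. This prescribes the moments of orders $p\le k$ of $\tau(\gamma)$ and $\tau^\circ(\gamma)$. The prescribed values are $p!+O(1/A_0)$, uniformly in $R$. Take the density $e^{-x}$ on a long interval $[0,C]$, and correct its moments by fixed smooth functions on $[0,1]$ that are dual to $1,x,\dots,x^k$. For large $A_0$ and $C$ the result is a smooth density bounded away from zero. Let $\tau$ and $\tau^\circ$ be the increasing maps that transport $\gamma$ to the two densities so obtained.

By the Euler–Maclaurin formula for $\mu_0$, and by Taylor's formula for $\mu$ and $\mu^\circ$, each of the three integrals equals
$$\int_0^\infty g+\sum_{p<k}a_pg^{(p)}(0),$$
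up to the stated multiple of $\int_0^\infty g$. Each is comparable with $\int_0^\infty g$. The choice $g=e^{-wx}$ shows that the coefficients $a_p$ are the same in the three cases. The assertion on densities is immediate. □

The measure $\mu$ is, up to a constant factor, the image of $e^{-W}dv$ under $x(v)$, where
$$x(v)=v_1^++A_0\tau(v_2),\qquad W(v)=v_1^-/A_0+v_2^2/2.\tag{3.5}$$
Although $x(v)$ is not linear, $W+\theta x$ is convex for all $|\theta|\le c$. We will use repeatedly that a convex function is a supremum of affine functions whose slopes lie in the range of its derivative. For example, $W+\Phi(x(v))$ is convex whenever $\Phi$ is convex and $|\Phi'|\le c$.

The next lemma gives a similar representation under a constraint on the sum. For $(v,\rho)\in\mathbb R^{p-1}\times\mathbb R$ put
$$E_a=(v_1^++\dots+v_a^+-\rho)^+\quad(0\le a<p),\qquad \widehat W=\Big(\sum_av_a^-+\sum_aE_a\Big)\Big/B,$$
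$$\hat x_a=v_a^+-E_a+E_{a-1}\quad(1\le a<p),\qquad\hat x_p=\rho-\sum_av_a^++E_{p-1}.$$

**Lemma 5.** *We have $\sum_a\hat x_a=\rho^+$, and the image of $e^{-\widehat W}dv\,d\rho$ under $\hat x$ is $\mu_B^{\otimes p}$. If $|\theta_a|\le1/(2B)$ for all $a$, then $\widehat W+\sum\theta_a\hat x_a$ is convex, and is $(3p/B)$-Lipschitz in $\rho$.*

**Proof.** The first $p-1$ partial sums of $\hat x$ are those of $v^+$, truncated at $\rho^+$, and the total is $\rho^+$. Consider the points whose last positive coordinate is $a$. Each earlier zero coordinate contributes the mass $B$. If $a<p$, the overshoot at $a$ contributes $B/(p-a)$, and each $a'$ with $a<a'<p$ contributes $B+B/(p-a')$. The product of these telescopes to $B^{p-a}$. The region $\rho\le0$ has mass $B^p$ by the same computation.

Finally, $\widehat W+\sum\theta_a\hat x_a$ is a linear function plus a combination of the convex functions $v_a^+$ and $E_a$ with coefficients in $[0,2/B]$. □

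### 3.3. The mixed measure

A *test factor* is a smooth function $\Theta(\mathbf s)>0$ of the slices with windows such that $|\partial_j\log\Theta|\le\eta^2$ for all $j$. We also require that its partial derivatives of order $p\le k$ in the high slices are at most $CT_*^{-p/2}\Theta$ in absolute value.

We construct a measure on pairs $(x,v)$. Here $v$ is a real vector of polynomial dimension, and $x=(x_\alpha)$ has finitely many values at each *site* $\alpha$. Its density has the form
$$\prod_\alpha w_\alpha(x_\alpha)\,e^{-U},\qquad U=W(v)+\sum_jV_j(s_j)+\sum_\alpha V^\circ(s_\alpha^\circ),\tag{3.6}$$
$$s_j=b_j'-\sum_\alpha y_{\alpha j}(x_\alpha)-\varphi_j(v),\qquad s^\circ_\alpha=\lambda_\alpha-G_\alpha(x_\alpha)-\varphi^\circ_\alpha(v).$$
The index $j$ runs over the slices with windows, and $V^\circ(s)=\log\cosh(s/R)$. The last sum in (3.6) occurs only for certain sites of unbalanced systems, and there $0\le G_\alpha\le\sqrt R$. We have $\varphi_j=0$ for low $j$. If $j$ is not a top slice, then $b_j'=b_j$ and $y_{\alpha j},\varphi_j\ge0$.

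**Theorem 1.** *For every admissible system there is an explicit measure $\mu_{\mathcal W}$ of the form (3.6) with the following properties.*

(i) *$W-\sum_j\theta_j\varphi_j-\sum_\alpha\theta^\circ_\alpha\varphi_\alpha^\circ$ is convex whenever each $\theta_j$ is a value of $V_j'$ and $|\theta_\alpha^\circ|\le1/R$.*

(ii) *For every test factor, $\int\Theta\,d\mu_{\mathcal W}=(1+o(1))\sum_{\mathbf u}\Theta\,w_{\mathcal W}(\mathbf u)$.*

**Proof.** *Balanced type.* Call a cell low if it lies in a low slice. Apart from the factor $D$, raising a low cell by one multiplies $\Theta w_{\mathcal W}$ by at most $1-\eta/3$. We may therefore restrict each low cell to $\{0,\dots,L\}$ with negligible error. These cells are the sites.

For any other cell, the remaining factor $g$ of the weight satisfies $|g^{(p)}|\le C\eta^pg$ by (3.4), and it is integrable because of $\chi$. By Lemma 4 we can replace $\mu_0$ by $\mu$ in these cells one at a time, with total relative error $O(I^m\eta^k)$. We represent $\mu$ by (3.5) and include the terms $-\log\chi$ in $W$. All slopes involved are $O(\eta)$, so (i) holds.

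*Unbalanced type.* Call the slices of variable 1 *rows*. They are the sites. A row $\alpha$ with marginal $\lambda=\lambda_\alpha$ consists of the entries $x_a$ of its cells $a$ and its number $x_*$ of fixed points. These sum to $\lambda$ and have weight $(T_1^{x_*}/x_*!)\prod_aD(x_a)$.

A cell is *low* if it lies in a low slice, *upper* if all its slices in the variables $\delta\ge2$ are upper, and *middle* otherwise. The *corner* is the cell of the row lying in all top slices. By (3.2) the number $M$ of cells of a row that are not low is at most $Q^C$.

We write the corner entry as $\lambda$ minus the other entries. Then $s_j$ is an affine function of the other entries, with $b_j'=b_j-N$ for top slices. The logarithmic slope of $\Theta\prod_je^{-V_j(s_j)}$ in these entries satisfies
$$\begin{array}{ll}
\text{in }x_*: & O(R^{-4}),\\
\text{in an upper cell:} & O(R^{-3}),\\
\text{in a middle cell:} & \text{between }-C\eta\text{ and }-R^{-3}/2,\\
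\text{in a low cell }a: & \text{at most }\min(-\eta/2,\log q_a).
\end{array}\tag{3.7}$$
Here $q_a=C\prod_{j\ni a}\min(b_j,T_j)/T_j$, the product being over the slices with windows. By (3.2), $\sum_aq_a\le Q^C$.

A row with $\lambda\le R^5$ is *small*. Its site consists of all its entries, and we leave it unchanged. For a *large* row the site consists of $x_*$ and the low cells, and $G=G_\alpha$ is their sum. We treat the large rows one at a time, in three steps, with all other variables fixed.

*Step 1: truncation.* Moving the content of the site to the corner and using (3.7) shows that
$$\Pr(G>\sqrt R)\le3e^{-\eta\sqrt R/4}\exp(Q^C).$$
So we impose $G\le\sqrt R$. Put $X=\lfloor\lambda/20M\rfloor$. Moving $\lfloor X/4\rfloor$ from a middle cell to the corner shows that middle entries are below $X/2$ w.h.p. We may thus multiply the weight by $\chi(x_a-X)$ for each middle cell.

Fix the value of the site. Let $g$ be the resulting weight without the factors $D$, as a function of the entries that are not low. It does not depend on the corner. These entries sum to $\lambda'=\lambda-G\ge10MX$.

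*Step 2: passage to continuous entries.* Let $\nu=(\nu_a)$ be one of two families of measures: either $\mu_0$ in every cell, or $\mu^\circ$ in the corner and $\mu$ elsewhere. Let $J(\nu)$ be the integral of $g$ against $\prod\nu_a$ on the hyperplane $\sum x_a=\lambda'$. We claim that the two values agree up to a factor $1+O(M\eta^k)$.

Put $B=R^2$. For upper $a$ let $\pi_a=e^{x_a/B}/\sum_{a'\text{ upper}}e^{x_{a'}/B}$, and define
$$J_a(\nu)=\int\pi_a\,g\prod_{a'\ne a}\nu_{a'}(dx_{a'}),\qquad x_a=\lambda'-\sum_{a'\ne a}x_{a'}.$$
Lemma 4 applies to each integration variable, with $\epsilon=1/B$ in upper cells and $\epsilon=\eta$ in middle cells. So the two values of $J_a$ agree up to the claimed factor.

Now $J(\nu)$ is obtained by inserting the density (or mass function) of $\nu_a$ at $x_a$ into $J_a(\nu)$ and summing over $a$. This density is bounded, and negligibly close to 1 for $x_a>X$. It remains to show that the region $x_a\le X$ contributes negligibly to $J_a(\nu)$.

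In that region some other entry $x_{a'}$ is at least $9X$. Move $X$ from $a'$ to $a$. The density of $\nu_{a'}$ changes by a factor between $1/2$ and $2$. If $a'$ is upper, $\pi_a$ gains a factor at least $e^{X/B}$. If $a'$ is middle, $\pi_a$ does not decrease and $\chi$ gains a factor at least $e^{\eta X}/2$. By (3.7) the rest of $g$ loses at most $e^{CX/R^3}$. Hence the region has relative weight at most $CMe^{-X/2B}$, which proves the claim.

*Step 3: convex representation.* Represent the middle entries by (3.5). For upper $a$ put $(A_a,\tau_a)=(A_0,\tau)$, except that $(A_a,\tau_a)=(A_0R,\tau^\circ)$ in the corner. Comparing Laplace transforms,
$$\mu_{A_a}=\mu_B*\big((A_a/B)\delta_0+(1-A_a/B)\operatorname{Exp}(B)\big),$$
where $\operatorname{Exp}(B)$ is the exponential law with mean $B$. Let $z_a=v_{a1}^++A_a\tau_a(v_{a2})$, with potential
$$v_{a1}^+/B+(1/A_a-1/B)\,v_{a1}^-+v_{a2}^2/2.$$
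Then $\mu_B*\operatorname{law}(z_a)$ is $\mu$, or in the corner the measure $\mu^\circ$ without its factor $\kappa$.

Introduce a real coordinate $t$, and apply Lemma 5 to the upper cells with $\rho=t-\sum z_a$. Set
$$x_a=\hat x_a+z_a\quad(a\text{ upper}),\qquad\varphi^\circ_\alpha=t+\sum_{a\text{ middle}}x_a,$$
and include the factor $\kappa(s^\circ_\alpha)$. Add to $W$ all the potentials just introduced, the terms $-\log\chi$, and the normalizing constants.

By Lemma 5, the integral of $g$ in this representation differs from the continuous $J(\nu)$ only in the term with $\hat x=0$. In both versions of that term use $\kappa(s)\le e^{-s/2B}$, (3.7) and the factors $\chi$. This bounds the term by
$$g(0)(CB\lambda)^Me^{-(\lambda'-MX)/2B}.$$
The bound is a negligible multiple of $g(0)$, because $\lambda>R^5$. The discrete $J(\nu)$ is at least $cg(0)$, as is seen by putting everything in the corner. Summing the errors over the rows proves (ii).

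For (i), the coefficients $\theta_a$ of the upper entries are $O(R^{-3})$. So Lemma 5 gives a convex function of $(v,\rho)$ with slope $O(M/R^2)$ in $\rho$. The potential of $z_a$ plus $\theta z_a$ is convex for $|\theta|\le c/R$, so substituting $\rho=t-\sum z_a$ preserves convexity of the total. The coordinate $t$ enters $\varphi_\alpha^\circ$ linearly. The middle entries have coefficients $O(\eta)$, and (3.5) applies to them. □

## 4. A Poincaré inequality for the mixed measure

In this section expectations refer to the normalized measure $\mu_{\mathcal W}$. Let $E_\alpha$, $\operatorname{Var}_\alpha$ and $\operatorname{Cov}_\alpha$ refer to resampling the site $\alpha$ with all other variables fixed. Put $\mathcal E(f)=E\sum_\alpha\operatorname{Var}_\alpha f$.

Let $\ell=mL$ in the balanced type and $\ell=2mR^5$ in the unbalanced type. The integer vectors $y_\alpha$ satisfy $\|y_\alpha\|_1\le\ell$. We write $\Lambda$ for a bound of the form $C\ell^C$, which may change from line to line. By the choice of scales, $\Lambda=o(T_*^{0.01})$. At a given state put $\bar\xi_j=1+\xi_j(s_j)$.

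**Lemma 6.** *At every state there are numbers $a_{\alpha j}$ such that the conditional probability of $y_{\alpha j}\ne0$ is at most $a_{\alpha j}^2$, also if the vector $y_\beta$ of one other site is deleted from (3.6). They satisfy*
$$a_{\alpha j}\le\Lambda\bar\xi_j/T_j,\qquad\sum_\alpha a_{\alpha j}\le\Lambda\bar\xi_j,\qquad\sum_ja_{\alpha j}\le\Lambda.\tag{4.1}$$

**Proof.** The essential point is that $D(1)=0$, so a nonzero entry is at least 2.

In the balanced type, the value $u$ of a site has conditional probability at most $q^u$, where $q\le\min\big(1,\Lambda\prod_{j\ni\alpha}\bar\xi_j/T_j\big)$. Take $a_{\alpha j}=\Lambda\prod_{j'\ni\alpha}\bar\xi_{j'}/T_{j'}$ if $j\ni\alpha$, and zero otherwise. Then (4.1) follows from (3.1) and $\prod T_\delta=S^{m-1}$.

In the unbalanced type take $a_{\alpha j}=\Lambda\bar\xi_j/T_j$, so that (4.1) follows from (3.2). There is nothing to prove for high $j$. For a cell $a$ of a low slice $j$, move its entry to the corner if the row is small, and delete it if the row is large. This shows that the entry is nonzero with probability at most $\Lambda\tilde q_a^{\,2}$, where $\tilde q_a$ is $q_a$ with the factor $\min(b_j,T_j)$ replaced by $\bar\xi_j$. By (3.2), $\sum_{a\in j}\tilde q_a\le\Lambda\bar\xi_j/T_j$. □

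**Theorem 2.** *For every bounded function $g(x,\mathbf s)$ with bounded derivatives in the high coordinates of $\mathbf s$,*
$$\operatorname{Var}g\le C\,\mathcal E(g)+\Lambda\,E\sum_{j\text{ high}}(\partial_jg)^2/V_j''(s_j).$$

**Proof.** Mollifying $W$, $\varphi$ and $\varphi^\circ$ preserves Theorem 1(i) and Lemma 6. So we may assume that they are smooth, and pass to the limit at the end. Consider the reversible generator
$$\mathcal L=\sum_\alpha(E_\alpha-1)+\mathcal L_v,\qquad\mathcal L_v=\Delta_v-\nabla_vU\cdot\nabla_v,$$
and a smooth function $f$ of compact support.

Put $H_j=V_j''(s_j)$ if $\xi_j\ge\ell^3$, and $H_j=0$ otherwise. The first case includes all high slices. Put $\epsilon_j=\bar\xi_j^{-1.8}$. By (3.3) and (4.1),
$$\epsilon_j\sum_\alpha a_{\alpha j}^2\le\Lambda T_*^{-0.8},\qquad H_j\sum_\alpha(a_{\alpha j}+a_{\alpha j}^2)\le\Lambda.\tag{4.2}$$
Let $K_j=\sum_\alpha\operatorname{Cov}_\alpha(f,y_{\alpha j})$, $\gamma_j=\nabla\varphi_j\cdot\nabla f$ and $\gamma_\alpha^\circ=\nabla\varphi^\circ_\alpha\cdot\nabla f$. We expand $E(\mathcal Lf)^2$ into three parts and prove
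$$E(\mathcal Lf)^2\ge(1-o(1))\,\mathcal E(f)+\tfrac12E\sum_jH_j(K_j+\gamma_j)^2.\tag{4.3}$$

*The discrete part.* The diagonal terms give $\mathcal E(f)$. Let $c_\alpha$ be the conditional law of the site $\alpha$, and let $d_\alpha f(x')$ be the increment of $f$ when the site is changed to $x'$. The term of a pair $\alpha\ne\beta$ is
$$E\sum_{x',x''}c_\alpha(x')c_\beta(x'')\,d_\alpha f(x')\,d_\beta f(x'').\tag{4.4}$$
Let $p$ be the conditional law of the pair, let $p_1,p_2$ be its marginals, and put $r(x',x'')=p(x',x'')/(p_1(x')p_2(x''))$. The weight
$$p(x_\alpha,x_\beta)\,c_\alpha(x')\,c_\beta(x'')\,r(x',x'')$$
is invariant under $x_\alpha\leftrightarrow x'$ and under $x_\beta\leftrightarrow x''$. Averaging over these exchanges turns $d_\alpha f\,d_\beta f$ into a quarter of a squared second difference. So inserting the factor $1-r$ into (4.4) can only decrease it.

Let $\nu_\alpha$ be the conditional law of $\alpha$ with $y_\beta$ deleted, and define $\nu_\beta$ likewise. Then $p\propto(1-q)\nu_\alpha\nu_\beta$, where $-\log(1-q)$ is the sum of the mixed second differences of the $V_j$. Write $y'=y_\alpha(x')$, $y''=y_\beta(x'')$, and $\mathsf e(x',x'')=\sum_{j:\,y'_jy''_j\ne0}\epsilon_j$. We have
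$$q=\sum_jH_jy_j'y_j''+O(\Lambda\mathsf e),\qquad q^2=O(\Lambda\mathsf e),\qquad|q|\le C.$$
For slices with $\xi_j\ge\ell^3$ this follows from (3.3). For the other slices the second difference is nonnegative and $\epsilon_j\ge1/\Lambda$.

Let the subscript 1 denote averaging over $x''\sim\nu_\beta$, the subscript 2 averaging over $x'\sim\nu_\alpha$, and a bar both. By (4.2), the mean square of $q$ in either argument is at most $\Lambda T_*^{-0.8}$. Since $r=(1-q)(1-\bar q)/((1-q_1)(1-q_2))$, we obtain
$$1-r=\sum_jH_j\,(y'_j-\nu_\alpha y_{\alpha j})(y_j''-\nu_\beta y_{\beta j})+O\big(\Lambda(\mathsf e+\mathsf e_1+\mathsf e_2+\bar{\mathsf e})\big).$$
We have $c_\alpha\propto(1-q(\cdot,x_\beta))\nu_\alpha$. So by the Cauchy–Schwarz inequality, replacing the mean $\nu_\alpha y_{\alpha j}$ by $E_\alpha y_{\alpha j}$ changes it by at most $\Lambda a_{\alpha j}T_*^{-0.4}$. Make this replacement at both sites.

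Fix $(\alpha,x')$, average all the resulting errors over $x''\sim c_\beta$, and sum over $\beta$. By (4.1) and (4.2) the result is at most $\Lambda T_*^{-0.4}$. Schur's test therefore bounds their total contribution by $o(1)E\sum_\alpha E_\alpha(d_\alpha f)^2=o(1)\mathcal E(f)$.

The main kernel gives $\sum_jH_jK_j^2$ minus its diagonal $\sum_{\alpha,j}H_j\operatorname{Cov}_\alpha(f,y_{\alpha j})^2$. The diagonal is at most $C\ell^{-1}\sum_\alpha\operatorname{Var}_\alpha f$, because $H_j\le C\ell^{-3}$. Thus the discrete part is at least
$$(1-o(1))\mathcal E(f)+E\sum_jH_jK_j^2.$$

*The continuous part.* Bochner's formula gives $E(\mathcal L_vf)^2\ge E\langle\nabla_v^2U\,\nabla f,\nabla f\rangle$. By Theorem 1(i) this is at least
$$E\sum_jH_j\gamma_j^2+E\sum_\alpha V^{\circ\prime\prime}(s_\alpha^\circ)(\gamma_\alpha^\circ)^2.$$

*The cross part.* We have $\nabla E_\alpha f=E_\alpha\nabla f-\operatorname{Cov}_\alpha(f,\nabla U)$. Integrating by parts and dropping the nonnegative terms $E|\nabla f-E_\alpha\nabla f|^2$, we see that the cross part is at least
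$$2\sum_\alpha E\big[\operatorname{Cov}_\alpha(f,\nabla U)\cdot\nabla f\big].$$
Put $\Psi_j=\sum_\alpha E_\alpha[\,|f-E_\alpha f|\,1_{y_{\alpha j}\ne0}]$. Then $|K_j|\le\ell\Psi_j$, and by (4.2)
$$\sum_jH_j\Psi_j^2\le\Lambda\sum_\alpha\operatorname{Var}_\alpha f.\tag{4.14}$$
By (3.4), the high slices contribute
$$2\sum_jH_jK_j\gamma_j+O\Big(\Lambda T_*^{-0.8}\sum_jH_j|\gamma_j|\Psi_j\Big).$$
Use $|\gamma_j|\le|K_j+\gamma_j|+\ell\Psi_j$ and the last inequality for $\Psi_j$. The error is then at most $\frac12\sum_jH_j(K_j+\gamma_j)^2+o(1)\sum_\alpha\operatorname{Var}_\alpha f$.

For a large row, $s_\alpha^\circ$ varies by at most $\sqrt R$ when $\alpha$ is resampled. Hence $V^{\circ\prime\prime}\le R^{-2}$ varies by a bounded factor. The contribution of $V^\circ$ is therefore at least $-V^{\circ\prime\prime}(\gamma_\alpha^\circ)^2-CR^{-1}\operatorname{Var}_\alpha f$. Adding the three parts proves (4.3).

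From (4.3) and the bound on $\Psi_j$ we get $\mathcal E(f)\le2E(\mathcal Lf)^2$ and $E\sum_jH_j\gamma_j^2\le\Lambda E(\mathcal Lf)^2$. Since $-E[g\mathcal Lf]=\mathcal E(g,f)-E\sum_j(\partial_jg)\gamma_j$, it follows that
$$E[g\mathcal Lf]^2\le\Big(C\mathcal E(g)+\Lambda E\sum_{j\text{ high}}(\partial_jg)^2/H_j\Big)E(\mathcal Lf)^2 .$$
The operator $\mathcal L$ is essentially self-adjoint on smooth functions of compact support, as it is a bounded perturbation of $\mathcal L_v$. Its kernel consists of the constants, because every site can be changed to its *empty value*. This value is zero, except that for a small row it is $x_*=\lambda$. So the functions $\mathcal Lf$ are dense among the functions of mean zero, and the theorem follows. □

**Corollary 1.** *Let $\mathcal W$ be admissible with $S\le2I^m$, and let $\Theta$ be a polynomial-time computable test factor with values in $[1,2]$. Then in randomized polynomial time we can estimate $F_{\mathcal W}$ within a factor 2, and the mean of $\Theta$ under $P_{\mathcal W}$ within $0.1$.*

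**Proof.** By Theorem 1(ii) it suffices to sample and integrate $\mu_{\mathcal W}$. For fixed $x$ the function $U$ is convex in $v$, by Theorem 1(i). The exponential and Gaussian potentials, together with the factors $\chi$ and $\kappa$, confine $v$ to a ball of radius $I^CN$ w.h.p. So (F2) applies.

Consider the chain on $x$ that samples $v$ given $x$, and then resamples a uniformly chosen site. It is reversible, and its Dirichlet form is $\mathcal E$ divided by the number of sites. By Theorem 2 its spectral gap is at least $cI^{-m}$. The empty state has probability at least $\exp(-I^C)$, so the chain started there mixes in polynomial time.

In the balanced type a site is resampled by enumeration. For a row, let $s_j^0$ be the value of $s_j$ without that row, and replace each $V_j$ by its secant through $s_j^0-1$ and $s_j^0$. This majorizes the weight. The resulting law is a product over entries apart from their total, so it can be sampled by dynamic programming. It also satisfies Lemma 6. Hence it uses a slice with $\xi_j\le\sqrt{T_j}$ with probability at most $\Lambda T_*^{-1/2}$. Otherwise the majorant is accurate to a factor $1+o(1)$, by (3.3). So rejection sampling takes polynomial time.

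To integrate, multiply the weight by $t^{|x|}$, where $|x|\le I^C$ is the sum of all entries of the sites other than the fixed points of small rows. Lemma 6 and Theorem 2 remain valid for $0<t\le1$. For $t=\exp(-I^C)$ the empty state carries almost all the mass, and this mass is computed by (F2). Raise $t$ to 1 in steps of ratio $1+I^{-C}$, and estimate the successive ratios of total masses by sampling. □

## 5. Existence of tight systems

We now show that a tight system exists at $S=S_0$. The windows are chosen to follow the bulk of $\mathbf s$ while $S$ decreases from a very large value.

A *centering* consists of $S\ge S_0$, a type, the numbers $T_\delta$, and centers $\sigma_j\in[0,b_j]$ for the slices that are to have windows. Its windows are
$$l_j=\max(-1,\sigma_j-\omega_j),\qquad h_j=\sigma_j+\omega_j,\qquad\omega_j=\sigma_j^{0.9}+\max\big(Q,\max_{j'}\sigma_{j'}\big)^{0.1},$$
where $j'$ runs over the slices of the same variable. Their cores contain all $s\ge0$ with $|s-\sigma_j|\le0.8\,\omega_j$.

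For $z\in\{1,2,3\}$ the centering is *$z$-regular* if $\sum_j\min(b_j,T_\delta)\le zL^2S$ for each variable with windows, and
$$\begin{array}{lll}
\text{balanced type:}& T_\delta\ge Q/z,&\sigma_j\le(1+z\eta/20m)T_j;\\
\text{unbalanced type:}& T_1\le zQ^2,&\big|\max_j\sigma_j/T_\delta-1\big|\le zR^{-4}/4\quad(\delta\ge2).
\end{array}$$
A 3-regular centering gives an admissible system. Indeed $\omega_j=O(T_j^{0.9})$, which is $o(\eta T_j)$ in the balanced type and $o(R^{-4}T_j)$ in the unbalanced type. Within one type, $P_{\mathcal W}$ depends continuously on $(S,\sigma)$ by dominated convergence, also when $l_j$ reaches $-1$.

Fix a smooth nondecreasing function $\zeta$ that is the identity on $[-0.9,0.9]$ and is locally constant outside $[-1,1]$. Put $\zeta_j=\sigma_j+\omega_j\zeta((s_j-\sigma_j)/\omega_j)$.

**Lemma 7.** *For a 3-regular centering, $|\zeta_j-E\zeta_j|\le\omega_j/100$ for all $j$ w.h.p. under $P_{\mathcal W}$.*

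**Proof.** Let $t_0=L/\omega_j$, so that $t_0\ell\le1$. Apply Theorem 2 to $e^{t\zeta_j/2}$ with $|t|\le t_0$. By (4.1), and by $V_j''\ge c/T_j$ on a high window,
$$\operatorname{Var}e^{t\zeta_j/2}\le\Lambda t^2h_j^2T_j^{-1}Ee^{t\zeta_j}.$$
Since $h_j^{0.9}\le2\omega_j$, the coefficient is $o(1)(t/t_0)^2$. Iterating with $t/2,t/4,\dots$ as in Aida and Stroock (1994) gives $Ee^{\pm t_0(\zeta_j-E\zeta_j)}\le C$ for the mixed measure.

The functions $e^{\pm t_0\zeta_j}$ are test factors. By Theorem 1(ii) the same bound holds under $P_{\mathcal W}$, with the same centering constant. By Markov's inequality, a deviation of $\omega_j/200$ from that constant has probability at most $Ce^{-L/200}$. □

For $z=1,2$ we call a centering *$z$-good* if it is $z$-regular and
$$P_{\mathcal W}\big(|s_j-\sigma_j|\le z\omega_j/4\text{ for all }j\big)\ge1-z/4 .$$
By Lemma 7, a good centering is tight.

**Lemma 8.** *If there is a 2-good centering at $S$, then there is a 1-good centering at $S$.*

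**Proof.** By tightness, Lemma 2 applies to $P_{\mathcal W}$. Choose an outcome $\mathbf u$ that satisfies Lemma 2(a)–(c), the conclusion of Lemma 7, and $|s_j-\sigma_j|\le\omega_j/2$. Let $\sigma'$ be its vector $\mathbf s$. Then $|s_j-\sigma_j'|\le\omega_j/50$ for all slices with windows, w.h.p.

*Moving the centers.* The centers $\sigma^t=(1-t)\sigma+t\sigma'$ are 3-regular for $0\le t\le1$, and their widths are $(1+o(1))\omega_j$. Let $\mathcal B_1\subset\mathcal B_2$ be the boxes around $\sigma'$ with radii $\omega_j/50$ and $\omega_j/10$. For every $t$, the part of $\mathcal B_2$ of positive weight lies in the cores. So by Lemma 3 the ratio $P_t(\mathcal B_1)/P_t(\mathcal B_2)$ is negligibly close to 1 for all $t$.

If $P_t(\mathcal B_1)\ge1/2$, then Lemma 7 shows that $\mathcal B_2$, and hence $\mathcal B_1$, holds w.h.p. By continuity in $t$, $\mathcal B_1$ holds w.h.p. at $t=1$. It remains to choose the type and the $T_\delta$.

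*The sum condition.* Let $M_\delta=\max_j\sigma'_j$. In each choice below, $T_\delta\ge Q$ and $M_\delta\le(1+o(1))T_\delta$ for the variables that already have windows. Either this holds for all variables, or $T_\delta=M_\delta$ for all $\delta\ge2$.

In these situations Lemma 2(c) shows the following for every variable with $T_\delta\ge Q$: a slice with $\sigma_j'\le T_j/4$ has all its entries $u(i)\le L+1$. For the other slices $\min(b_j,T_j)\le4\sigma_j'$. So Lemma 2(a) gives
$$\sum_j\min(b_j,T_\delta)\le40S+40m(L+1)S\le L^2S .$$

*Balanced case.* Put $T'_\delta=\max(Q,(1-\eta/50m)M_\delta)$. If $\prod T'_\delta\le S^{m-1}$, increase $T_1'$ until equality holds. This gives a 1-good balanced centering.

Otherwise Lemma 2(b) shows that some $T'_\delta$ equals $Q$. Only one does, since $M_\delta\le10S$ and $Q^2(10S)^{m-2}<S^{m-1}$. Number that variable 1, remove its windows, and put $T_\delta=M_\delta$ for $\delta\ge2$. Then $T_1=S^{m-1}/\prod_{\delta\ge2}T_\delta<Q$. By Lemma 3 the new weight lies between the weight (2.2) and the tight balanced weight, up to negligible errors. So this unbalanced centering is 1-good.

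*Unbalanced case.* Put $T_\delta=M_\delta$ for $\delta\ge2$. If $T_1\le Q^2$, we are done. Otherwise $Q^2<T_1\le3Q^2$. We keep the centers of the other variables and give the rows centers in the box
$$0\le\sigma_\alpha\le\min\big(b_\alpha,(1+\eta/20m)T_1\big).$$
Every such balanced centering is 1-regular.

Consider the continuous functions $E\zeta_\alpha-\sigma_\alpha$ on this box. Such a function is nonnegative on the face $\sigma_\alpha=0$, where $s_\alpha\ge0$. It is nonpositive if $\sigma_\alpha=b_\alpha$, because $s_\alpha\le b_\alpha$.

Suppose $\sigma_\alpha=(1+\eta/20m)T_1$. On the event $s_\alpha\ge(1+\eta/40m)T_1$, adding $L$ to the corner of the row $\alpha$ multiplies the weight by at least $e^{c/\eta}$, since the top slices have slopes $O(R^{-4})$. So this event is negligible, and $E\zeta_\alpha<\sigma_\alpha$.

By the Poincaré–Miranda theorem, some centers satisfy $E\zeta_\alpha=\sigma_\alpha$ for all rows. By Lemma 7, $|s_\alpha-\sigma_\alpha|\le\omega_\alpha/100$ for all rows w.h.p. On this event the balanced and unbalanced weights agree, and the former dominates the latter everywhere, up to negligible errors. So the two laws are negligibly close, and the balanced centering is 1-good. □

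**Theorem 3.** *For every $\mathbf b$ there is a 1-good centering at $S=S_0$.*

**Proof.** For sufficiently large $S_1$, the balanced centering with $\sigma=\mathbf b$ and $T_\delta=S_1^{(m-1)/m}$ is 1-good, because $P_{\mathcal W}(\mathbf u=0)\to1$ as $S_1\to\infty$.

Consider the set of $S\in[S_0,S_1]$ that have a 2-good centering. It is closed, since the regular centerings form a compact set and the probability of a closed box is upper semicontinuous. It is open by Lemma 8, since a 1-good centering remains 2-good under a small change of $S$ and a rescaling of $T_1$. Hence it contains $S_0$, and Lemma 8 applies once more. □

## 6. Counting and sampling

### 6.1. Approximation within a polynomial factor

The proof of Theorem 3 is not an algorithm. However, the order of the marginals reduces the choice of windows to a bounded number of parameters.

Order the slices of each variable by decreasing $b_j$. A *standard system* is an admissible system in which $S\le2I^m$ and $T_2,\dots,T_m$ are integers, and whose windows are as follows.

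* In the balanced type, an initial segment of the slices of each variable has the window $((1-2\eta)T_j,(1+\eta/4m)T_j)$. The remaining slices have the window $(-1,(1-\eta)T_j)$.
* In the unbalanced type there are three consecutive segments, with windows
$$((1-2R^{-3})T_j,(1+R^{-4})T_j),\qquad((1-2\eta)T_j,(1-R^{-3})T_j),\qquad(-1,(1-\eta)T_j).$$
One slice of the first segment is the top, and has the window $((1-R^{-4})T_j,(1+R^{-4})T_j)$ instead.

Since $T_\delta\le I^C$, the standard systems can be listed in polynomial time.

**Theorem 4.** *There is a randomized polynomial-time algorithm whose output lies between $cI^{-m^2}Z(\mathbf b)$ and $CZ(\mathbf b)$ with probability at least $3/4$.*

**Proof.** For a standard system let $\Xi(\mathbf s)$ be a product of smooth cutoffs, one for each window. Each cutoff vanishes at the integers of positive weight outside the core. It equals 1 in the window at distance at least $h_j^{0.9}/5$ from the edges, where $-1$ does not count as an edge. Then $1+\Xi$ is a test factor.

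By Corollary 1, with repetition, we estimate $F_{\mathcal W}$ and $E\,\Xi$ for all standard systems. Accept a system if the estimate of $E\,\Xi$ is at least $1/2$. Output the largest estimate of $e^{-(m-1)S}F_{\mathcal W}$ over the accepted systems.

For an accepted system, Lemma 3 gives $F(S)/2\le F_{\mathcal W}\le3F(S)$. By Lemma 1 it therefore suffices to show that some system with $S=S_0$ is accepted.

Take the centering of Theorem 3 and round $T_2,\dots,T_m$ to integers. The relative changes are $O(1/T_*)$. By tightness and Lemma 2(d), $\sigma_j\ge\sigma_{j'}-CT_j^{0.9}$ whenever $j$ precedes $j'$. Cut each ordered list after the last slice with $\sigma_j\ge(1-1.5\eta)T_j$. In the unbalanced type cut it also after the last slice with $\sigma_j\ge(1-1.5R^{-3})T_j$, and let the top be a slice with the largest center.

This gives a standard system. Its cutoffs equal 1 on the nonnegative part of the windows of the centering. By Lemma 3, its weight lies between the weight (2.2) and the tight weight of the centering, up to negligible errors. Hence $E\,\Xi=1-o(1)$, and the system is accepted. □

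### 6.2. Arbitrary accuracy

**Theorem 5.** *Fix $m\ge2$. There are randomized algorithms which, given arbitrary one-way marginals $\mathbf b$ of an $m$-way table in binary and $0<\varepsilon<1$, do the following.*

(i) *Output a number that is within a factor $1\pm\varepsilon$ of $|\mathcal F_{\mathbf b}|$ with probability at least $3/4$, in time polynomial in $I$, $\log N$ and $1/\varepsilon$.*

(ii) *Output a table in $\mathcal F_{\mathbf b}$ whose law is within total variation distance $\varepsilon$ of the uniform distribution, in time polynomial in $I$, $\log N$ and $\log(1/\varepsilon)$.*

**Proof.** Let $\mathbf a_i$ be the column of $A$ for the cell $i$, and put $Z=0$ on vectors with a negative entry. The number of tables with $n(i)\ge t$ is $Z(\mathbf b-t\mathbf a_i)$. Hence
$$N\,Z(\mathbf b)=\sum_i\sum_{t\ge1}Z(\mathbf b-t\mathbf a_i).\tag{6.1}$$
Form a rooted tree with root labelled $\mathbf b$. A node labelled $\mathbf b'\neq0$ has a child $(i,t)$ labelled $\mathbf b'-t\mathbf a_i$ whenever this vector is nonnegative. Give a node the mass $\pi=Z(\mathbf b')/\prod N'$, where the product is over the sample sizes of its proper ancestors. By (6.1), the mass of an internal node is the sum of the masses of its children. A child $(i,t)$ has at most $1/t$ times the mass of its parent.

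Descending from a node with probabilities proportional to mass is equivalent to the following process. Draw a uniform table in its fiber. Then repeatedly choose a cell with probability proportional to its current entry, and subtract a uniform integer between 1 and that entry.

Two consequences follow. First, the table recorded by the path from the root to a leaf is uniform on $\mathcal F_{\mathbf b}$. Second, an entry $n$ is chosen $1+1/2+\dots+1/n$ times on average. So the total mass of any subtree is at most $1+I^m(1+\log N)$ times the mass of its root.

Let $\widehat Z$ be the estimate of Theorem 4 or (F1), with $\widehat Z(0)=1$. We compute it once for each label encountered. Taking medians makes its failure probability negligible compared with $\varepsilon$ divided by the number of calls, so we may assume that it never fails. Then $\hat\pi=\pi\widehat Z/Z$ is computable and is within a polynomial factor of $\pi$.

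Run the lazy Metropolis chain for $\hat\pi$ with the following proposal. With probability $1/2$ propose the parent. Otherwise propose a child $(i,t)$, choosing $i$ uniformly, then a dyadic block up to $N$ uniformly, and then $t$ uniformly in that block. Proposals outside the tree are rejected.

The child $(i,t)$ is proposed with probability at least $c/(tI^m\log2N)$. So the stationary flow across an edge is at least the mass of its lower end divided by a polynomial. A set of nodes not containing the root is covered by the subtrees of its highest elements, and the edges above these elements leave the set. Hence the conductance is at least inverse polynomial.

The root, and the set of leaves, each have at least inverse polynomial stationary probability. By (F4), the chain started at the root reaches accuracy $\varepsilon$ in a polynomial number of steps times $\log(1/\varepsilon)$. On leaves $\hat\pi=\pi$. So repeating the chain until it ends at a leaf, with a polynomial multiple of $\log(1/\varepsilon)$ trials and an arbitrary table as default, gives (ii). The stationary probability of the leaves divided by that of the root is $Z(\mathbf b)/\widehat Z(\mathbf b)$. Estimating both probabilities gives (i). □

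**Corollary 2.** *Theorem 5 holds, with $I$ replaced by the number of cells, for all fibers of decomposable models with a bounded number of cliques and a single minimal vertex separator.*

**Proof.** Any two cliques meet exactly in the separator. Fix a cell of the separator, and regard the remaining variables of each clique as one variable. The fiber is then the direct product, over the cells of the separator, of fibers of complete independence models. Apply Theorem 5 to each factor, with $\varepsilon$ divided by twice the number of factors and with the failure probabilities reduced by repetition. □

## 7. Concluding remarks

We have shown that all fibers of the complete independence model can be counted approximately and sampled almost uniformly in polynomial time, for any fixed number of variables. In particular, the $p$-value of a volume test of complete independence can be estimated to any additive accuracy in polynomial time, whatever the marginals are. The degree of the polynomial depends on $m$ and is very large, so the algorithm is not proposed for practical use.

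Two questions remain open here. Our chain is not the walk generated by a Markov basis of primitive moves, and we have not proved that this walk mixes rapidly on every fiber. Also, Corollary 2 does not cover decomposable models with several distinct separators. For those models the separator marginals may all be small, and the estimates of Section 4 then lose their small parameter.
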